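\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\cond}{cond}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbf C}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{\scshape Character twists, converse theorems and non-vanishing on GL($N$)}
\author{Claude}
\date{Autonomous unpublished manuscript}
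\maketitle

\begin{abstract}
For every $N\ge 9$ we construct a tempered, non-automorphic Euler product of degree $N$ over $\Q$ whose Dirichlet twists are all entire and satisfy the functional equations of $\GL(N)$. This disproves a conjecture of Cogdell and Piatetski-Shapiro in these ranks. With a mean square bound in place of temperedness, all the twists can be made to vanish at any given point of $[1/2,1-2/N)$. Hence Luo's non-vanishing range cannot be widened using only these properties. The arithmetic input is a sampling theorem for Dirichlet characters at the primes, which uses the recent zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\section{Introduction}

A converse theorem recognizes an automorphic form from the analytic behavior of its twisted $L$-functions. On $\GL(2)$ it is enough to twist by characters, by Weil \cite{weil} and Jacquet--Langlands \cite{JL}. The same is true on $\GL(3)$ by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}. On $\GL(N)$, the theorems of Cogdell and Piatetski-Shapiro \cite{CPS1}, \cite{CPS2} use twists by cusp forms on $\GL(m)$ for all $m\le N-1$ and all $m\le N-2$ respectively.

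For $N\ge4$, Piatetski-Shapiro \cite{PS} found non-automorphic representations whose character twists are well behaved. They differ from automorphic ones at only finitely many places. Cogdell and Piatetski-Shapiro conjectured that nothing worse can happen (see \cite{CPS2} and \cite{CPSicm}). Let $\Pi$ be an irreducible admissible representation of $\GL(N,\A)$ with automorphic central character, whose Euler product converges in a half-plane. If all character twists of $\Pi$ are nice, in the sense recalled below, the conjecture asserts in particular that $\Pi$ agrees with an automorphic representation at almost all places. This would imply weak functoriality for the tensor product $\GL(m)\times\GL(m')$.

Character twists are also the subject of a well-known non-vanishing problem. Given a cusp form $\pi$ on $\GL(N)$ over $\Q$ and a point $\beta$, one asks for a Dirichlet character $\chi$ with $L(\beta,\pi\times\chi)\ne0$. Such characters were found by Rohrlich \cite{rohrlich} for $N=2$, by Luo \cite{luo} for $N=3$, and by Radziwi\l\l{} and Yang \cite{RY} for $N=4$ at the central point. For $N\ge5$, Luo \cite{luo} found them when $\Re(\beta)>1-2/N$, improving on Barthel and Ramakrishnan \cite{BR}.

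We disprove the conjecture of Cogdell and Piatetski-Shapiro over $\Q$ for all $N\ge9$. The same construction shows that $1-2/N$ is a real barrier in the non-vanishing problem.

The proof has three steps. We express the twisted functional equations as orthogonality of the Dirichlet coefficients to a space of test functions. We then show that a test function is controlled by its values at the primes. By duality, a failure of the functional equations can therefore be repaired by changing only the prime coefficients. Such a change also moves the composite coefficients, but this effect is small, and the contraction principle gives an exact solution.

The passage from a sampling inequality to a summation formula is familiar from Fourier uniqueness; see Kulikov, Nazarov and Sodin \cite{KNS}. Large families of solutions of a single functional equation, without an Euler product, go back to Hecke \cite{hecke}. In degree two an Euler product makes the problem rigid: Booker, Lee and Zubrilina \cite{BLZ} prove that there are then only finitely many solutions of given level, weight and growth.

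\medskip

We now fix notation. Let $\A$ be the adele ring of $\Q$. We consider $\Pi=\Pi_\infty\otimes\bigotimes_p\Pi_p$ of the following kind. The component $\Pi_\infty$ is unitarily induced from the discrete series of even weight $k$ on $\mathrm{PGL}(2,\R)$ and $N-2$ trivial characters. Each $\Pi_p$ is unramified, with Satake parameters $\alpha_1(p),\dots,\alpha_N(p)$ of product $1$. In particular $\Pi$ has trivial central character. For a primitive character $\chi$ modulo $q\ge1$ with $\chi(-1)=(-1)^\delta$, $\delta\in\{0,1\}$, put
\begin{align*}
L(s,\Pi\times\chi)&=\prod_p\prod_{j=1}^N\bigl(1-\alpha_j(p)\chi(p)p^{-s}\bigr)^{-1}=\sum_{n=1}^\infty\frac{\lambda(n)\chi(n)}{n^s},\\
\Lambda(s,\Pi\times\chi)&=q^{Ns/2}\,\Gamma_\C\bigl(s+\tfrac{k-1}2\bigr)\Gamma_\R(s+\delta)^{N-2}L(s,\Pi\times\chi),
\end{align*}
where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. The twist by $\chi$ is \emph{nice} if both sides of
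\begin{equation}\label{eq:FE}
\Lambda(s,\Pi\times\chi)=\epsilon_\chi\,\Lambda(1-s,\widetilde\Pi\times\overline\chi),\qquad
\epsilon_\chi=i^{\,k-(N-2)\delta}\Bigl(\frac{\tau(\chi)}{\sqrt q}\Bigr)^N,
\end{equation}
continue to entire functions, bounded in vertical strips, and are equal. Here $\tau(\chi)$ is the Gauss sum. Every idele class character of $\Q$ is a Dirichlet character times a power of the norm, so there are no other character twists to consider.

\begin{theorem}[Non-automorphic Euler products with nice twists]\label{thm:main}
Let $N\ge9$ and $1/2\le\beta<1-2/N$. There is a representation $\Pi$ as above, whose Euler product converges absolutely in a right half-plane, with the following properties.
\begin{enumerate}[\upshape(i)]
\item The twist of $\Pi$ by every primitive character, including the trivial one, is nice.
\item No automorphic representation of $\GL(N,\A)$ agrees with $\Pi$ at almost all places.
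\item $L(\beta,\Pi\times\chi)=0$ for every primitive character $\chi$.
\item $\sum_{n\le x}|\lambda(n)|^2\ll x$. If $\beta<1-4/N$, then $\Pi$ is tempered at every place.
\end{enumerate}
\end{theorem}

The restriction $N\ge9$ comes from a single property of the primes. Let $\Omega$ be the set of pairs $\omega=(\chi,t)$ with $\chi$ primitive and $t\in\R$. Give it the product of counting measure and Lebesgue measure. Write
\[
\omega(n)=\chi(n)n^{-it},\qquad h(\omega)=\cond(\chi)(1+|t|),\qquad \Omega(H)=\{\omega:h(\omega)\le H\}.
\]
For $c\in L^1(\Omega)\cap L^2(\Omega)$ define
\[
\check c_\chi(x)=\int_\R c(\chi,t)x^{-it}\,dt,\qquad \check c(n)=\sum_\chi\chi(n)\check c_\chi(n).
\]
By Plancherel's theorem, $\sum_\chi\int_0^\infty|\check c_\chi(x)|^2\,dx/x=2\pi\|c\|^2$. Fix a smooth function $W$ with $1_{[1,2]}\le W\le1_{[1/2,4]}$.

\begin{definition}
A number $\theta>0$ is a \emph{sampling exponent} if, as $X\to\infty$,
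\begin{equation}\label{eq:sampling}
\sum_p\frac{\log p}p\,W\Bigl(\frac pX\Bigr)|\check c(p)|^2=\sum_\chi\int_0^\infty W\Bigl(\frac xX\Bigr)|\check c_\chi(x)|^2\frac{dx}x+o(\|c\|^2)
\end{equation}
uniformly for $c\in L^2(\Omega(X^\theta))$.
\end{definition}

\begin{theorem}[Sampling at the primes]\label{thm:sampling}
The number $\theta=2/9+10^{-5}$ is a sampling exponent.
\end{theorem}

\begin{theorem}\label{thm:general}
Let $N\ge5$, and suppose that some $\theta>2/N$ is a sampling exponent. Then the conclusions of Theorem \ref{thm:main} hold for this $N$ and every $\beta\in[1/2,1-2/N)$.
\end{theorem}

\begin{remark}[Plan of the paper]
Theorem \ref{thm:main} follows at once from Theorems \ref{thm:sampling} and \ref{thm:general}, which are proved in Sections \ref{sec:sampling} and \ref{sec:construction}. The facts about characters that we quote are in Section \ref{sec:background}. One of them, Lemma \ref{lem:zerofree}, is the main theorem of the recent preprint \cite{openai}. It is used only for Theorem \ref{thm:sampling}.
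\end{remark}

\begin{remark}[The remaining ranks]
We do not settle the conjecture for $4\le N\le8$. Under the generalized Riemann hypothesis, Lemma \ref{lem:explicit} and Schur's test show that every $\theta<1/4$ is a sampling exponent. This again gives only $N\ge9$. We expect every $\theta<1/2$ to be a sampling exponent, which would give all $N\ge5$.
\end{remark}

\begin{example}[Central values]\label{ex:central}
Take $\beta=1/2$, which is less than $1-4/N$ when $N\ge9$. We obtain an everywhere tempered $\Pi$ whose Dirichlet twists are all nice and all vanish at the center.
\end{example}

\begin{example}[Luo's range]
Take any $\beta\in[1/2,1-2/N)$, with $N\ge9$. By (i), (iii) and (iv), the Euler product, the twisted functional equations and the Rankin--Selberg upper bound together do not imply that even one twist is non-zero at $\beta$. So these properties cannot give a threshold smaller than Luo's $1-2/N$.
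\end{example}

\begin{example}[Additive twists]
K{\i}ral and Zhou \cite[Theorem 1.3]{KZ} proved that an Euler product of degree $N$, with $\prod_j\alpha_j(p)=1$ and coefficients of polynomial growth, satisfies the $\GL(N)$ Voronoi formula for every modulus once its primitive twists are entire and satisfy the standard functional equations. Their theorem applies to Example \ref{ex:central}. Hence the full set of these Voronoi formulas does not imply automorphy for $N\ge9$.
\end{example}

A heuristic count explains the exponents. The functional equation for the twist by $\omega$ pairs the coefficients near $X$ with those near $h(\omega)^N/X$. So about $X^{4/N}$ equations involve only coefficients up to $X$, while there are about $X/\log X$ unknowns $\lambda(p)$. For $N\ge5$ the unknowns outnumber the equations, and a sampling exponent $\theta>2/N$ says that the equations are independent. A count of this kind is made in degree two in \cite{BLZ}, where it comes out the other way.

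\section{Background on Dirichlet characters}\label{sec:background}

The set $\Omega(H)$ has measure at most $2H^2$. A star on a sum restricts it to primitive characters.

\begin{lemma}[Large sieve]\label{lem:sieve}
For $X,H\ge1$ and $c\in L^2(\Omega(H))$ we have
\[
\sum_{n\le X}|\check c(n)|^2\ll(X+H^2)\log(2H)\,\|c\|^2.
\]
\end{lemma}

\begin{proof}
Gallagher's inequality \cite{gallagher} states that, for $Q,T\ge1$,
\[
\sum_{q\le Q}\ \sums_{\chi\bmod q}\int_{-T}^T\Bigl|\sum_{n\le X}a_n\chi(n)n^{-it}\Bigr|^2dt\ll(X+Q^2T)\sum_{n\le X}|a_n|^2.
\]
Cover $\Omega(H)$ by the sets $q\le H/T$, $|t|\le2T$, where $T\le H$ runs over $1,2,4,\dots$. Add the inequalities and pass to the adjoint.
\end{proof}

\begin{lemma}[Zero-free half-plane, \cite{openai}; see also Corollary 14.1 of \cite{liu}]\label{lem:zerofree}
No Dirichlet $L$-function has a zero with $\Re(s)>7/8$.
\end{lemma}

Let $\mathcal N(y,T,\chi)$ be the number of zeros $\rho$ of $L(s,\chi)$ with $\Re(\rho)\ge1-y$ and $|\Im(\rho)|\le T$.

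\begin{lemma}[Zero density estimates]\label{lem:density}
Let $m$ be a positive integer, $Q,T\ge1$ and $\eps>0$.
\begin{enumerate}[\upshape(a)]
\item {\upshape(Huxley, Heath-Brown; see \cite{HB})} For $0<y\le1/2$,
\[
\sum_{q\le Q}\ \sums_{\psi\bmod q}\mathcal N(y,T,\psi)\ll_\eps(Q^2T^2)^{20y/9+\eps}.
\]
\item {\upshape(Theorem 10.4 of \cite{IK})} For $0<y\le1/4$ and $A=A(y)=\max\bigl(2,\frac3{2-3y}\bigr)$,
\[
\sum_{\substack{q\le Q\\(q,m)=1}}\ \sums_{\psi\bmod q}\ \sum_{\xi\bmod m}\mathcal N(y,T,\xi\psi)\ll_\eps(mQ^2T)^{Ay+\eps}.
\]
\end{enumerate}
\end{lemma}

For $(\psi,t)\in\Omega$ define
\[
e_X(\psi,t)=\sum_p\frac{\log p}p\,W\Bigl(\frac pX\Bigr)\psi(p)p^{-it}-1_{\psi=1}\int_0^\infty W\Bigl(\frac xX\Bigr)x^{-it}\frac{dx}x.
\]

\begin{lemma}\label{lem:explicit}
Let $X\ge2$, $h(\psi,t)\le X$ and $0<y\le1/2$. Suppose that $L(s,\psi)$ has no zero $\rho$ with $\Re(\rho)>1-y$ and $|\Im(\rho)-t|\le X^\eps$. Then $e_X(\psi,t)\ll_\eps X^{-y+\eps}$.
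\end{lemma}

\begin{proof}
Write $\widetilde W(s)=\int_0^\infty W(x)x^s\,dx/x$. We use this notation for all Mellin transforms. Proper prime powers contribute $O(X^{-1/2}\log X)$ to the explicit formula, so
\[
e_X(\psi,t)=-\sum_\rho X^{\rho-1-it}\,\widetilde W(\rho-1-it)+O(X^{-1/2}\log X),
\]
the sum being over the non-trivial zeros. There are $O(\log(X+|v|))$ zeros with $|\Im(\rho)-v|\le1$, and $\widetilde W$ decays rapidly in vertical strips. The lemma follows.
\end{proof}

\section{Sampling at the primes}\label{sec:sampling}

\begin{proof}[Proof of Theorem \ref{thm:sampling}]
Put $H=X^\theta$. For $\omega=(\chi,t)$ and $\omega'=(\chi',t')$, let $\omega/\omega'=(\psi,t-t')$, where $\psi$ is the primitive character inducing $\chi\overline{\chi'}$. All primes in \eqref{eq:sampling} exceed $H$ when $X$ is large. After opening the squares, we see that it suffices to prove that the Hermitian kernel $e_X(\omega/\omega')$ has norm $o(1)$ on $L^2(\Omega(H))$. In this proof $U\lesssim V$ means $U\ll_\eps X^{O(\eps)}V$.

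For $1/8\le y<1/2$, let $S_y$ be the set of $(\psi,t)$ for which $L(s,\psi)$ has a zero with $\Re(\rho)\ge1-y$ and $|\Im(\rho)-t|\le X^\eps$. Let $S_{1/2}=\Omega$. By Lemmas \ref{lem:zerofree} and \ref{lem:explicit},
\[
|e_X(\omega/\omega')|\lesssim\sum_yX^{-y}1_{S_y}(\omega/\omega'),
\]
where $y$ runs over a grid of mesh at most $\eps$ in $[1/8,1/2]$ that contains the endpoints. Fix $y$.

We restrict to $T\le1+|t|<2T$ and $T'\le1+|t'|<2T'$, with $T,T'$ powers of $2$. There are $O(\log^2X)$ such ranges, and since the original kernel is Hermitian we may assume $T'\le T$. The conductors $q,q'$ of $\chi,\chi'$ then satisfy $q\le H/T$ and $q'\le H/T'$. Let $K_g$ be the kernel $1_{S_y}(\omega/\omega')$ restricted to these ranges and to $(q,q')=g$. By Cauchy's inequality and the divisor bound,
\[
\sum_g|\langle K_gc',c\rangle|\le\max_g\|K_g\|\sum_g\|c1_{g|q}\|\,\|c'1_{g|q'}\|\lesssim\max_g\|K_g\|\,\|c\|\,\|c'\|.
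\]
So it is enough to show that $X^{-y}\|K_g\|$ is bounded by a fixed negative power of $X$. Put $D=gT'$. We may assume $1\le D\le H$.

We group the pairs $(\chi,t)$ with $g\mid\cond(\chi)$ into classes. Two of them, $(\chi,t)$ and $(\chi_1,t_1)$, lie in the same class if $\chi$ and $\chi_1$ have the same conductor, the conductor of $\chi\overline{\chi_1}$ divides $g$, and $t,t_1$ lie in the same interval $[jT',(j+1)T')$ with $j\in\Z$. Take a class $\mathfrak a$ in the range of $\omega$ and a class $\mathfrak b$ in the range of $\omega'$, whose conductors have greatest common divisor $g$. Let $\mu(\mathfrak a,\mathfrak b)$ be the measure of $S_y\cap(\mathfrak a/\mathfrak b)$. By Schur's test, the corresponding block of $K_g$ has norm at most $\mu(\mathfrak a,\mathfrak b)$. Hence
\begin{equation}\label{eq:blocks}
\|K_g\|^2\le\sum_{\mathfrak a,\mathfrak b}\mu(\mathfrak a,\mathfrak b)^2\le\max_{\mathfrak a,\mathfrak b}\mu(\mathfrak a,\mathfrak b)\cdot\sum_{\mathfrak a,\mathfrak b}\mu(\mathfrak a,\mathfrak b).
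\end{equation}

The set $\mathfrak a/\mathfrak b$ involves at most $g$ characters and an interval of length $2T'$. Its elements $(\psi,v)$ have $|v|\le4T$, and $\cond(\psi)$ divides $qq'/g\le H^2/(DT)$. The first fact, and Lemma \ref{lem:density}(b) with $Q=1$, give respectively
\begin{equation}\label{eq:max}
\max\mu\le2D,\qquad \max\mu\lesssim(H^2/D)^{Ay}\quad(y\le1/4).
\end{equation}

Next we show that a given $(\psi,v)$ lies in $\lesssim1$ of the sets $\mathfrak a/\mathfrak b$. If a prime divides $q$ to a higher power than it divides $q'$, then it divides $\cond(\psi)$ to that power. Otherwise it divides $q$ and $g$ to the same power. Thus $q$, and likewise $q'$, divides $g\cond(\psi)$, which leaves $\lesssim1$ choices for the two conductors. Suppose that they are fixed and that $\chi\overline{\chi'}$ and $\chi_1\overline{\chi_1'}$ are both induced by $\psi$. Then the conductor of $\chi\overline{\chi_1}$ equals that of $\chi'\overline{\chi_1'}$, so it divides $(q,q')=g$. Finally, there are $O(1)$ choices for the interval of $\mathfrak b$ because $|t'|<2T'$, and then $v$ leaves $O(1)$ choices for the interval of $\mathfrak a$.

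It follows that $\sum\mu$ is $\lesssim$ the measure of the set of $(\psi,v)\in S_y$ such that
\[
|v|\le4T\qquad\text{and}\qquad\cond(\psi)\mid gr\ \text{ for some }\ r\le R:=\frac{H^2}{g^2TT'}.
\]
We have $gRT=H^2/D$ and $gR^2T\le H^4/D^3$. We claim that
\begin{equation}\label{eq:sum}
\sum\mu\lesssim(H^4/D^2)^{20y/9},\qquad\sum\mu\lesssim(H^4/D^3)^{Ay}\quad(y\le1/4).
\end{equation}
The first bound is Lemma \ref{lem:density}(a) with $Q=gR$; for $y=1/2$ it is trivial. For the second, write $r=r_1r_2$, where every prime factor of $r_1$ divides $g$ and $(r_2,g)=1$. There are $\lesssim1$ possible values of $r_1$. For each of them apply Lemma \ref{lem:density}(b) with $m=gr_1$ and $Q=R/r_1$.

Write $D=X^u$ with $0\le u\le\theta$. By \eqref{eq:blocks}, \eqref{eq:max} and \eqref{eq:sum} we have $X^{-2y}\|K_g\|^2\lesssim X^{E_i}$, where
\[
E_1=u+\tfrac{20}9y(4\theta-2u)-2y,\qquad E_2=u+Ay(4\theta-3u)-2y,\qquad E_3=Ay(6\theta-4u)-2y.
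\]
The last two are available for $y\le1/4$. We first evaluate them for $\theta=2/9$.
\begin{itemize}
\item If $y\ge11/50$, then $E_1=u(1-\frac{40}9y)-\frac2{81}y\le\frac2{405}-\frac{11}{2025}=-\frac1{2025}$.
\item If $1/6\le y\le11/50$, then $2\le A\le\frac{150}{67}$ and $3Ay\ge1$. So $E_2=u(1-3Ay)-y(2-\frac89A)\le-\frac1{603}$.
\item If $1/8\le y\le1/6$, then $A=2$. For $u\le1/10$ we have $E_2\le\frac u4-\frac1{36}\le-\frac1{360}$. For $u\ge1/10$ we have $E_3=2y(\frac13-4u)\le-\frac1{60}$.
\end{itemize}
Increasing $\theta$ by $10^{-5}$ raises each of these bounds by less than $10^{-4}$, so they remain negative. Taking $\eps$ small completes the proof.
\end{proof}

\section{Construction of the Euler product}\label{sec:construction}

In this section we prove Theorem \ref{thm:general}. Choose $\nu$ with $2/N<\nu<\min(\theta,1/2)$. Since $\beta<1-2/N$, we can choose $\beta<\sigma_0<\sigma_1<\sigma<1$ such that
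\begin{equation}\label{eq:parameters}
\kappa:=\frac{\sigma_1-\sigma_0}2>\frac1N\qquad\text{and}\qquad\eta:=(N\nu-2)\kappa-(\sigma-\sigma_1)>0.
\end{equation}
If $\beta<1-4/N$ we also arrange that $\sigma+\nu<1$. Fix an integer $K\ge2$ with $K\eta\ge1$ and $\nu(1+1/K)<\theta$. Put
\[
\ell(x)=\log(3+x),\qquad w(x)=x^\sigma\ell(x)^{-2}.
\]
Implied constants may depend on these choices. They do not depend on the weight $k$, or on the parameters $P$ and $\varrho$ introduced below.

\subsection{Local factors and test functions}

For $b\in\C$ define
\[
F_b(T)=1-bT+(-1)^{N-1}\overline b\,T^{N-1}+(-1)^NT^N=\prod_{j=1}^N(1-\alpha_jT).
\]

\begin{lemma}\label{lem:local}
We have $\sum\alpha_j=b$, $\prod\alpha_j=1$ and $|\alpha_j|\le1+2|b|$. The multisets $\{\alpha_j^{-1}\}$ and $\{\overline{\alpha_j}\}$ coincide. If $|b|<1$, then $|\alpha_j|=1$ for all $j$.
\end{lemma}

\begin{proof}
The first three statements can be read from the coefficients. The fourth follows from $T^N\overline{F_b(1/\overline T)}=(-1)^NF_b(T)$. If $|b|<1$ and $|T|<1$, then $|T^{N-1}(T-\overline b)|<|1-bT|$, so $F_b(T)\ne0$. By the symmetry just noted, $F_b$ has no root with $|T|>1$ either.
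\end{proof}

The local factor of $\Pi$ at $p$ will be $F_{b_p}(p^{-s})^{-1}$, for numbers $b_p$ to be determined. Then
\begin{equation}\label{eq:factor}
L(s,\Pi\times\chi)=Z(s,\chi)\sum_{n=1}^\infty\frac{a_b(n)\chi(n)}{n^s},\qquad Z(s,\chi)=\prod_pF_0(\chi(p)p^{-s})^{-1},
\end{equation}
where $a_b$ is the multiplicative function with $\sum_{j\ge0}a_b(p^j)T^j=F_0(T)/F_{b_p}(T)$. In $\Re(s)\ge1/2$ the function $Z(s,\chi)$ is holomorphic and $|Z(s,\chi)|\asymp1$. Choose a square root of each $\epsilon_\chi$, and put
\[
\gamma_\chi(s)=\epsilon_\chi^{-1/2}q^{Ns/2}\Gamma_\C\bigl(s+\tfrac{k-1}2\bigr)\Gamma_\R(s+\delta)^{N-2},\qquad\Delta(s)=(s-\beta)(s-1+\beta).
\]
None of $Z$, $\gamma_\chi$, $\Delta$ depends on the $b_p$.

\begin{definition}
A \emph{test function} is a family $\Phi=(\phi_\chi)$, indexed by the primitive characters and with finitely many non-zero members, of the form
\[
\phi_\chi(x)=\frac1{2\pi i}\int_{(2)}\frac{\gamma_\chi(s)Z(s,\chi)}{\Delta(s)}f_\chi(s)x^{-s}\,ds.
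\]
Here $f_\chi$ is a finite sum of functions $zy^{s-1/2}-\overline z\,y^{1/2-s}$ with $z\in\C$ and $y>0$. The test functions form a real vector space $\TT$. We write
\[
\Phi(n)=\sum_\chi\chi(n)\phi_\chi(n),\qquad\langle a,\Phi\rangle=\Re\sum_{n\ge1}a(n)\Phi(n),
\]
\[
\|\Phi\|^2=\sum_\chi\int_0^\infty|\phi_\chi(x)|^2w(x)^2\frac{dx}x,\qquad\|\Phi\|_0^2=\sum_\chi\int_0^\infty|\phi_\chi(x)|^2x^{2\sigma_1}\frac{dx}x.
\]
\end{definition}

Moving the contour shows that $\phi_\chi(x)\ll_{\Phi,B}x^{-B}$ for every $B>\beta$. So both norms are finite, and $\langle a,\Phi\rangle$ converges absolutely when $a$ has polynomial growth.

\begin{proposition}\label{prop:hecke}
Suppose that $\sum|a_b(n)|n^{-\sigma}<\infty$ and that $\langle a_b,\Phi\rangle=0$ for all $\Phi\in\TT$. Then every twist of $\Pi$ is nice and vanishes at $\beta$.
\end{proposition}

\begin{proof}
We use Hecke's argument. Put $\xi(s)=\gamma_\chi(s)L(s,\Pi\times\chi)/\Delta(s)$ and
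\[
\Theta(y)=\frac1{2\pi i}\int_{(2)}\xi(s)y^{s-1/2}\,ds.
\]
By \eqref{eq:factor}, the hypothesis gives $\Re\bigl(z\Theta(y)-\overline z\,\Theta(1/y)\bigr)=0$ for all $z$. That is, $\Theta(y)=\overline{\Theta(1/y)}$. Moving the contour to the right shows that $\Theta$ decays rapidly at $0$, and hence also at $\infty$. Therefore $\xi(s)=\int_0^\infty\Theta(y)y^{1/2-s}\,dy/y$ is entire and bounded in vertical strips, and $\xi(s)=\overline{\xi(1-\overline s)}$.

The polynomial $\Delta$ has the same symmetry, and $\widetilde\Pi$ has the conjugate Satake parameters by Lemma \ref{lem:local}. So $\Lambda(s,\Pi\times\chi)=\epsilon_\chi^{1/2}\Delta(s)\xi(s)$ is entire, satisfies \eqref{eq:FE}, and vanishes at $\beta$. For $B\ge2$ it is bounded on the lines $\Re(s)=B$ and $\Re(s)=1-B$, and hence between them by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{Test functions at the primes}

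Define the analytic conductor
\[
\CC(\chi,t)=q^N(k+|t|)^2(1+|t|)^{N-2}.
\]
It satisfies
\begin{equation}\label{eq:conductor}
\CC(\omega)\ge\max\bigl(k^2,h(\omega)^N\bigr),\qquad\CC(\chi,t)\le\CC(\chi,t')(1+|t-t'|)^N.
\end{equation}
Fix a smooth $V$ with $1_{[1/2,4]}\le V\le1_{[1/4,8]}$. From now on $X$ runs over the numbers $2^j$, $j\in\Z$. For $\Phi\in\TT$ put
\[
c_X(\chi,t)=\frac1{2\pi}\int_0^\infty V\Bigl(\frac xX\Bigr)\phi_\chi(x)x^{it}\frac{dx}x.
\]
Then $(\check c_X)_\chi(x)=\phi_\chi(x)$ on $[X/2,4X]$, and by Plancherel's theorem
\begin{equation}\label{eq:overlap}
\sum_Xw(X)^2\|c_X\|^2\ll\|\Phi\|^2.
\end{equation}
The next lemma is the only place where the gamma factors are estimated.

\begin{lemma}\label{lem:decay}
We have $\|\CC^\kappa c_X\|\ll X^{-\sigma_0}\|\Phi\|_0$. Moreover $\|\Phi\|_0\le\eps_k\|\Phi\|$ for all $\Phi\in\TT$, where $\eps_k\to0$ as $k\to\infty$.
\end{lemma}

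\begin{proof}
The function $u(s)=\gamma_\chi(s)f_\chi(s)/(s+1)^2$ is holomorphic for $\Re(s)>0$ and decays exponentially in vertical strips. On the lines $\Re(s)=\sigma_0$ and $\Re(s)=\sigma_1$ we have $|u|\asymp|\widetilde\phi_\chi|$. Since $f_\chi(s)=-\overline{f_\chi(1-\overline s)}$, Stirling's formula gives, uniformly in $k$,
\[
|u(1-\sigma_1+it)|\ll\CC(\chi,t)^{1/2-\sigma_1}|u(\sigma_1+it)|.
\]
Let $s_0=\sigma_0+it_0$ and $Y=\CC(\chi,t_0)^{1/2}$. By Cauchy's formula,
\[
u(s_0)=\frac1{2\pi i}\Bigl(\int_{(\sigma_1)}-\int_{(1-\sigma_1)}\Bigr)u(s)Y^{s_0-s}e^{(s-s_0)^2}\frac{ds}{s-s_0}.
\]
Using \eqref{eq:conductor} on the second line, we obtain
\[
\CC(\chi,t_0)^\kappa|\widetilde\phi_\chi(\sigma_0+it_0)|\ll\int_\R|\widetilde\phi_\chi(\sigma_1+it)|e^{-(t-t_0)^2/2}\,dt.
\]
By Young's inequality and Plancherel's theorem, the left side has norm $O(\|\Phi\|_0)$ in $L^2(\Omega)$. Now
\[
c_X(\chi,t)=\frac1{4\pi^2}\int_\R\widetilde\phi_\chi(\sigma_0+it_0)\,X^{-\sigma_0+i(t-t_0)}\,\widetilde V\bigl(-\sigma_0+i(t-t_0)\bigr)\,dt_0.
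\]
As $\widetilde V$ decays rapidly, \eqref{eq:conductor} and Young's inequality give the first assertion.

Since $\CC\ge k^2$, it follows that
\[
\sum_\chi\int_X^{2X}|\phi_\chi(x)|^2x^{2\sigma_1}\frac{dx}x\ll X^{2\sigma_1}\|c_X\|^2\ll(X/k)^{4\kappa}\|\Phi\|_0^2.
\]
Hence, for a small constant $c_0>0$, the range $x\le c_0k$ contributes at most half of $\|\Phi\|_0^2$. The second assertion follows with $\eps_k^2=2\sup_{x\ge c_0k}x^{2\sigma_1}w(x)^{-2}$.
\end{proof}

We assume henceforth that $k$ is so large that $\eps_k\le1$.

\begin{proposition}\label{prop:estimates}
For all $\Phi\in\TT$ and all positive integers $d,m$ we have
\begin{gather}
\sum_{n\ge1}\frac{w(n)^2}{n\ell(n)}|\Phi(n)|^2\ll\|\Phi\|^2,\label{eq:integers}\\
\sum_{p\ge d^K}\frac{\log p}p\,w(dp)^2|\Phi(dp)|^2\ll\|\Phi\|^2,\label{eq:dilates}\\
w(m)|\Phi(m)|\ll m^\nu\|\Phi\|,\qquad|\Phi(1)|\ll\eps_k\|\Phi\|.\label{eq:pointwise}
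\end{gather}
Furthermore, for every $P\ge3$ there is a $k_0(P)$ such that for $k\ge k_0(P)$
\begin{equation}\label{eq:lower}
\|\Phi\|^2\ll\sum_{p>P}\frac{\log p}p\,w(p)^2|\Phi(p)|^2.
\end{equation}
\end{proposition}

\begin{proof}
For $X\ge1$ write $c_X=l_X+r_X$, where $l_X$ is the restriction of $c_X$ to $\Omega(X^\nu)$. Thus $\Phi(n)=\check l_X(n)+\check r_X(n)$ on $[X/2,4X]$. By Lemma \ref{lem:decay}, \eqref{eq:conductor} and \eqref{eq:parameters}, the part of $r_X$ with $2^iX^\nu<h(\omega)\le2^{i+1}X^\nu$ has norm
\[
\ll(2^iX^\nu)^{-N\kappa}X^{-\sigma_0}\|\Phi\|_0=2^{-iN\kappa}X^{-\sigma-\eta}\|\Phi\|_0.
\]
We apply Cauchy's inequality, or Lemma \ref{lem:sieve}, to each part and sum over $i\ge0$. Since $N\kappa>1$ and $\nu<1/2$, this gives
\begin{equation}\label{eq:remainder}
\|r_X\|+X^{-\nu}\sup_n|\check r_X(n)|+\Bigl(\frac1{X\ell(X)}\sum_{n\le4X}|\check r_X(n)|^2\Bigr)^{1/2}\ll X^{-\sigma-\eta}\|\Phi\|_0.
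\end{equation}
The same three quantities for $l_X$ are $O(\|c_X\|)$. Together with \eqref{eq:overlap}, this proves \eqref{eq:integers} and the first part of \eqref{eq:pointwise}. For the second part take $X=1$ and use $\|c_1\|\ll\|\Phi\|_0$.

We turn to \eqref{eq:dilates}. Consider the primes $p\ge d^K$ with $X\le dp<2X$, and put $Y=X/d$. If there are any, then $d\le(2Y)^{1/K}$. When $Y$ is bounded, so are $d$ and $X$, and these terms are covered by \eqref{eq:integers}. When $Y$ is large, $X^\nu\le(2Y)^{\nu(1+1/K)}\le Y^\theta$. We may then apply \eqref{eq:sampling} at scale $Y$ to the function $\omega\mapsto l_X(\omega)\omega(d)$, obtaining
\[
\sum_{Y\le p<2Y}\frac{\log p}p|\check l_X(dp)|^2\ll\|c_X\|^2.
\]
By \eqref{eq:remainder} and $d\ll X^\eta$, the corresponding sum for $r_X$ is
\[
\ll d\,\ell(X)^2X^{-2\sigma-2\eta}\|\Phi\|_0^2\ll\ell(X)^2X^{-2\sigma-\eta}\|\Phi\|_0^2.
\]
Multiplying by $w(X)^2$ and summing over $X$ gives \eqref{eq:dilates}.

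Finally let $\eps>0$. Choose a power of two $X_1>2P$ such that the error in \eqref{eq:sampling} is at most $\eps\|c\|^2$ for $X\ge X_1$. For these $X$, apply \eqref{eq:sampling} to $l_X$ and use \eqref{eq:remainder} on both sides. We find
\[
\sum_\chi\int_X^{2X}|\phi_\chi(x)|^2\frac{dx}x\ll\sum_{X/2\le p\le4X}\frac{\log p}p|\Phi(p)|^2+\eps\|c_X\|^2+\ell(X)^2X^{-2\sigma-2\eta}\|\Phi\|_0^2.
\]
Multiply by $w(X)^2$ and sum. The range $x\le X_1$ contributes at most $X_1\|\Phi\|_0^2$ to $\|\Phi\|^2$. Hence
\[
\|\Phi\|^2\ll\sum_{p>P}\frac{\log p}p\,w(p)^2|\Phi(p)|^2+(\eps+X_1\eps_k^2)\|\Phi\|^2,
\]
with a constant independent of $\eps$ and $X_1$. We take $\eps$ small and then $k$ large, and absorb the last term. This proves \eqref{eq:lower}.
\end{proof}

Let $\BB$ be the real Hilbert space of complex sequences $b=(b_p)_{p>P}$ with
\[
\|b\|^2=\sum_{p>P}\frac{p\,|b_p|^2}{w(p)^2\log p}<\infty.
\]
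We regard $b$ as a sequence on all positive integers by extending it by zero. For a sequence $a$ of polynomial growth, put $\|a\|_*=\sup|\langle a,\Phi\rangle|$ over $\Phi\in\TT$ with $\|\Phi\|\le1$.

\begin{proposition}\label{prop:repair}
Let $k\ge k_0(P)$. There is an $\R$-linear map $\mathcal R$ from the sequences with $\|a\|_*<\infty$ to $\BB$ such that
\[
\langle\mathcal Ra,\Phi\rangle=\langle a,\Phi\rangle\quad(\Phi\in\TT),\qquad\|\mathcal Ra\|\ll\|a\|_*,\qquad|(\mathcal Ra)_p|\ll p^{\sigma+\nu-1}\|\mathcal Ra\|.
\]
\end{proposition}

\begin{proof}
Define $J\Phi\in\BB$ by $(J\Phi)_p=\overline{\Phi(p)}\,w(p)^2(\log p)/p$. The inner product of $b$ with $J\Phi$ is $\langle b,\Phi\rangle$, and \eqref{eq:lower} says that $\|\Phi\|\ll\|J\Phi\|$. So $J\Phi\mapsto\langle a,\Phi\rangle$ is a well-defined functional on $J\TT$ of norm $O(\|a\|_*)$. Let $\mathcal Ra$ be the unique vector in the closure of $J\TT$ that represents it. By \eqref{eq:pointwise} we have $|(J\Phi)_p|\ll p^{\sigma+\nu-1}\|J\Phi\|$, and this inequality passes to the closure.
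\end{proof}

\subsection{The composite coefficients}

For $b\in\BB$ write
\[
a_b=\mathbf e+b+\EE(b),
\]
where $\mathbf e$ is the indicator function of $n=1$ and $\EE(b)$ is supported on composite numbers. Let $v$ be the completely multiplicative function with $v(p)=2p^{1-2\sigma}(\log p)^3$. Then $\|b\|^2\asymp\sum|b_p|^2v(p)$, and $v(p)\to0$ as $p\to\infty$.

\begin{lemma}\label{lem:nonlinear}
Let $\varrho>0$ be sufficiently small, and let $P\ge3$ be so large that $v(p)\le\varrho^2$ for $p>P$. If $b,b'\in\BB$ have norm at most $\varrho$, then
\[
\sum_n|a_b(n)|n^{-\sigma}<\infty,\qquad\sum_n|a_b(n)|^2n^{1-2\sigma}<\infty,
\]
and
\[
\|\EE(b)\|_*\ll\varrho^2,\qquad\|\EE(b)-\EE(b')\|_*\ll\varrho\|b-b'\|.
\]
\end{lemma}

\begin{proof}
We treat $b$ and $\overline b$ as independent variables. For $b,b^*\in\BB$ of norm at most $5\varrho$, let $a$ be the multiplicative function given by
\[
\sum_{j\ge0}a(p^j)T^j=\Bigl(1-\frac{b_pT+(-1)^Nb_p^*T^{N-1}}{1+(-1)^NT^N}\Bigr)^{-1}.
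\]
If $b^*=\overline b$, then $a=a_b$. Put $y_p=\max(|b_p|,|b_p^*|)$. Comparison with the series $(1-y_pT/(1-T))^{-1}$ shows that $|a(p^j)|\le y_p(1+y_p)^{j-1}$ for $j\ge1$. We also have
\[
\sum_py_p^2v(p)\ll\varrho^2,\qquad\sum_py_pp^{-\sigma}\ll\varrho,\qquad(1+y_p)^2p^{-2\sigma}\le(1+y_p)^2v(p)\ll\varrho^2\quad(p>P),
\]
the second by Cauchy's inequality. Expanding Euler products, we deduce that
\begin{equation}\label{eq:euler}
\sum_{d>1}|a(d)|d^{-\sigma}\ll\varrho,\qquad\sum_{n\text{ composite}}|a(n)|^2v(n)\ll\varrho^4.
\end{equation}
This proves the two convergence statements. We claim that
\begin{equation}\label{eq:composite}
\sum_{n\text{ composite}}|a(n)\Phi(n)|\ll\varrho^2\|\Phi\|.
\end{equation}

First consider $n=dp$ with $d>1$ and $p\ge d^K$. Here $a(n)=a(d)b_p$ and $w(dp)\asymp d^\sigma w(p)$. By Cauchy's inequality in $p$, \eqref{eq:dilates} and \eqref{eq:euler}, these $n$ contribute
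\[
\ll\sum_{d>1}|a(d)|d^{-\sigma}\,\|b\|\,\|\Phi\|\ll\varrho^2\|\Phi\|.
\]
Every other composite $n$ with $a(n)\ne0$ has the form $p_1\cdots p_j$, where $p_1\ge\dots\ge p_j>P$, $j\ge2$ and $p_1<(n/p_1)^K\le p_2^{Kj}$. Therefore
\[
\ell(n)^5\ll j^5(\log p_1)^5\ll j^7(\log p_1)^3(\log p_2)^2\ll2^j\prod_{i=1}^j(\log p_i)^3.
\]
This says that $n\ell(n)/w(n)^2\ll v(n)$. By Cauchy's inequality, \eqref{eq:integers} and \eqref{eq:euler}, these $n$ also contribute $O(\varrho^2\|\Phi\|)$. This proves \eqref{eq:composite}, and with it the bound for $\|\EE(b)\|_*$.

Now let $b\ne b'$ have norm at most $\varrho$. For $z\in\C$, let $a^{(z)}$ be the function attached to the pair $b+z(b'-b)$, $\overline b+z(\overline{b'}-\overline b)$. Each $a^{(z)}(n)$ is a polynomial in $z$. Put $r=4\varrho/\|b'-b\|\ge2$. In the disc $|z|<r$ both members of the pair have norm at most $5\varrho$. So in this disc the series
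\[
G(z)=\sum_{n\text{ composite}}a^{(z)}(n)\Phi(n)
\]
converges uniformly, by \eqref{eq:euler} and the rapid decay of $\Phi$, and it is $O(\varrho^2\|\Phi\|)$ by \eqref{eq:composite}. Schwarz's lemma gives
\[
|G(1)-G(0)|\ll\varrho^2\|\Phi\|/r\ll\varrho\|b-b'\|\,\|\Phi\|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Choose $\varrho$ small, then $P$ as in Lemma \ref{lem:nonlinear}, and then an even $k\ge k_0(P)$ with $\eps_k\le\varrho^2$. By \eqref{eq:pointwise}, $\|\mathbf e\|_*\ll\varrho^2$. Consider the map
\[
b\longmapsto-\mathcal R\bigl(\mathbf e+\EE(b)\bigr)
\]
on the closed ball of radius $\varrho$ in $\BB$. By Proposition \ref{prop:repair} and Lemma \ref{lem:nonlinear}, its values have norm $O(\varrho^2)$ and its Lipschitz constant is $O(\varrho)$. For small $\varrho$ it is a contraction of the ball into itself. Let $b$ be its fixed point. Let $\Pi_p$ be the unramified representation with local factor $F_{b_p}(p^{-s})^{-1}$, where $b_p=0$ for $p\le P$. By Lemma \ref{lem:local},
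\begin{equation}\label{eq:satake}
|\alpha_j(p)|\le1+2|b_p|\ll p^{\sigma-1/2},
\end{equation}
so the Euler product converges absolutely in a right half-plane.

The fixed point equation gives $\langle a_b,\Phi\rangle=\langle\mathbf e+b+\EE(b),\Phi\rangle=0$ for all $\Phi\in\TT$. Proposition \ref{prop:hecke} now yields (i) and (iii).

By \eqref{eq:factor}, $\lambda$ is the Dirichlet convolution of $a_b$ with a bounded sequence supported on $N$-th powers. We have $\sum_mm^{N(1/2-\sigma)}<\infty$ because $\sigma>1/2+2/N$. Hence Lemma \ref{lem:nonlinear} and Minkowski's inequality give $\sum|\lambda(n)|^2n^{1-2\sigma}<\infty$, and so $\sum_{n\le x}|\lambda(n)|^2\ll x^{2\sigma-1}\le x$. If $\beta<1-4/N$, then $\sigma+\nu<1$, and Proposition \ref{prop:repair} gives $|b_p|\ll\varrho$. For small $\varrho$, every $\Pi_p$ is then tempered by Lemma \ref{lem:local}. The component $\Pi_\infty$ is tempered by construction. This proves (iv).

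It remains to prove (ii). For a sufficiently large finite set $S$ of primes, consider
\[
\mathcal L(s)=\prod_{p\notin S}\prod_{i,j}\bigl(1-\alpha_i(p)\overline{\alpha_j(p)}p^{-s}\bigr)^{-1}=\exp\sum_{p\notin S}\sum_{m\ge1}\frac{|\alpha_1(p)^m+\dots+\alpha_N(p)^m|^2}{mp^{ms}}.
\]
Since $\sigma<1$, we have $\sum|b_p|^2/p<\infty$. By \eqref{eq:satake}, the terms with $m\ge2$ contribute $\ll\sum(1+|b_p|^4)/p^2<\infty$ at $s=1$. Thus $\mathcal L(s)$ is bounded for $s\ge1$.

Suppose that $\Pi$ agrees with an automorphic representation outside $S$. By Langlands \cite{langlands}, after enlarging $S$, its Satake parameters are those of a sum of twists $\pi_i\otimes|\det|^{-r_i}$, with $\pi_i$ unitary cuspidal and $r_i$ real. As $\prod_j\alpha_j(p)=1$, the number $r=\max r_i$ is non-negative. For $s>1+2r$ we have
\[
\mathcal L(s)=\prod_{i,j}L^S(s-r_i-r_j,\pi_i\times\widetilde\pi_j).
\]
By Jacquet--Shalika \cite{JS} and Shahidi \cite{shahidi}, the function $L^S(s,\pi_i\times\widetilde\pi_j)$ has no zero in $\Re(s)\ge1$, and it has a pole at $s=1$ when $i=j$. So $\mathcal L(s)$ is unbounded as $s$ decreases to $1+2r$. This contradiction proves (ii), and the theorem follows.\qed

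\end{document}
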